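\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[myheadings]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
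\DeclareMathOperator{\Cov}{Cov}

\title{Edge and bulk universality for random matrix products in the critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the log singular values of a product of $M\asymp N$ independent $N\times N$ matrices with i.i.d.\ real or complex entries have the same local statistics as Brownian motion on the general linear group, both at the top edge and in the bulk. This confirms a conjecture of Ahn. Convergence at the edge holds if and only if the entries satisfy $s^3\,\PP(|x|>s)\to0$, and a finite fourth moment suffices in the bulk. For right invariant factors we remove the support hypothesis from Ahn's edge theorem, and we extend it to the bulk and to real and quaternionic matrices. The proofs recover the local spectrum from a diagonal block of bounded size in a QR factorization.
\end{abstract}

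\maketitle

\section{Introduction}

Let $\F$ be $\R$, $\C$ or $\HH$, and put $\beta=\dim_\R\F$. Given independent $N\times N$ random matrices $X(1),X(2),\ldots$ over $\F$, we write $y_1(M)\ge\cdots\ge y_N(M)$ for the squared singular values of
\[ Y(M):=X(M)\cdots X(1). \]
Such products model transport in disordered media and signal propagation in deep networks. The regime $M\asymp N$ is critical: the spacings and the fluctuations of the numbers $\log y_j(M)$ are then both of order one.

Ahn \cite{Ahn23} proved that in this regime the largest $\log y_j$ behave like those of Brownian motion on $\GL(N,\C)$, provided the factors are complex and right unitarily invariant, with singular values bounded above and below. He conjectured that the same statistics govern products of matrices with i.i.d.\ entries, at the edge and in the bulk. He also predicted extensions of his theorem to the bulk, to factors with small singular values, and to the other symmetry classes. This paper proves these statements.

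\subsection{Brownian motion on $\GL(N,\F)$ and its local limits}

The words unitary and Hermitian are understood over $\F$. We write $\Tr$ for the real part of the trace and $\tr$ for its normalization with $\tr 1=1$. Hermitian matrices carry the inner product $\Tr HH'$, and $\Delta$ is the corresponding Laplacian.

\begin{definition}
Let $\mathsf B$ be the Brownian motion on $N\times N$ Hermitian matrices with generator $\beta^{-1}\Delta$. We denote by $\sP^{(N)}$ the solution of the It\^o equation
\[ d\sP=\sP^{1/2}\,d\mathsf B\,\sP^{1/2},\qquad \sP(0)=1, \]
and by $\mathsf y_1(t)\ge\cdots\ge\mathsf y_N(t)$ its eigenvalues.
\end{definition}

Up to a linear time change and a deterministic scalar factor, $\sP^{(N)}=\mathsf Y^*\mathsf Y$ for a Brownian motion $\mathsf Y$ on $\GL(N,\F)$. Below, $\Rightarrow$ denotes convergence of finite dimensional distributions as $N\to\infty$, jointly in the index $j$ and the time $t>0$.

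\begin{theorem}\label{thm:limits}
There are real-valued processes $(\xi_j(t))_{j\ge1}$ and $(\zeta_j(t))_{j\in\Z}$, with laws depending only on $\beta$, such that
\[ \log\mathsf y_j(t)-\log N\Rightarrow\xi_j(t),\qquad
\log\mathsf y_{k+j}(t)+kt-\log\frac{N-k}{k}\Rightarrow\zeta_j(t). \]
The second limit holds for every sequence $k=k(N)$ with $k\to\infty$ and $N-k\to\infty$.
\end{theorem}

For $\beta=2$, the process $\log \mathsf y_j(t)$ is $\xi_j^{(N)}(t/4)-Nt/2$ in the notation of \cite{Ahn23}, so $\xi$ is the line ensemble constructed there.

\subsection{Main results}

We begin with independent entries.

\begin{theorem}\label{thm:iid}
Let $\F=\R$ or $\C$. Let the entries of $\sqrt N X(m)$ be i.i.d.\ copies of a fixed random variable $x$ with $\E x=0$ and $\E|x|^2=1$, and with $\E x^2=0$ if $\F=\C$.
\begin{enumerate}[(i)]
\item If
\begin{equation}\label{eq:tail}
\lim_{s\to\infty}s^3\,\PP(|x|>s)=0,
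\end{equation}
then $\log y_j(\lfloor tN\rfloor)-\log N\Rightarrow\xi_j(t)$. Conversely, if this convergence holds jointly in $j$ at one time $t>0$, then \eqref{eq:tail} holds.
\item Suppose $\E|x|^4<\infty$, and put $\kappa=\E|x|^4-1-2/\beta$. If $k\to\infty$ and $k/N\to\alpha\in[0,1)$, then
\[ \log y_{k+j}(\lfloor tN\rfloor)-\lfloor tN\rfloor\log\Big(1-\frac kN\Big)-\log\frac{N-k}{k}+\kappa\alpha t\;\Rightarrow\;\zeta_j\Big(\frac{t}{1-\alpha}\Big). \]
\end{enumerate}
\end{theorem}

The result for invariant factors needs some notation. For $P\ge0$, let $P_b$ be the top left $b\times b$ corner of $P$. For $0\le a<b$, let $P[a,b]$ be the Schur complement of $P_a$ in $P_b$, that is,
\[ w^*P[a,b]\,w=\min_{v\in\F^a}\,(v\oplus w)^*P_b\,(v\oplus w),\qquad w\in\F^{b-a}. \]
For a nonzero $n\times n$ matrix $A\ge0$ put $\sv(A)=\frac1n\big(\tr A^2/(\tr A)^2-1\big)$. For a deterministic $N\times N$ matrix $A\geq 0$ of rank greater than $k$ and a Haar unitary $U$, put
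\[ c_k(A)=\E\log\tr\big((U^*AU)[k,N]\big),\qquad \delta_k(A)=\E\,\sv\big((U^*AU)[k,N]\big). \]
These are functions of the spectrum of $A$, with $c_0(A)=\log\tr A$ and $\delta_0(A)=\sv(A)$.

\begin{theorem}\label{thm:inv}
Let $\F=\R$, $\C$ or $\HH$. Suppose that the $X(m)$ are independent and nonzero, and that $X(m)U$ has the law of $X(m)$ for every unitary $U$. Put $A(m)=X(m)^*X(m)$. Let $k=0$ or $k\to\infty$, and assume that for every $t>0$
\begin{equation}\label{eq:clock}
\sum_{m\le tN}\delta_k(A(m))\to\gamma(t)\quad\text{in probability},
\end{equation}
where $\gamma:(0,\infty)\to(0,\infty)$ is continuous and $\gamma(0+)=0$.
\begin{enumerate}[(i)]
\item If $k=0$, then
\[ \log y_j(\lfloor tN\rfloor)-\sum_{m\le tN}\log\tr A(m)-\log N\Rightarrow\xi_j(\gamma(t)). \]
\item Let $k\to\infty$. Suppose there are $C,\e>0$ with $k+\e N\le N$ such that, for each $t$, with probability tending to one, every $A(m)$ with $m\le tN$ has at least $k+\e N$ eigenvalues above $\|A(m)\|/C$. Then
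\[ \log y_{k+j}(\lfloor tN\rfloor)-\sum_{m\le tN}c_k(A(m))-\log\frac{N-k}{k}\Rightarrow\zeta_j(\gamma(t)). \]
\end{enumerate}
\end{theorem}

For $\F=\C$, part (i) is \cite[Theorem 1.4]{Ahn23} with its first hypothesis deleted. The factors may be singular, and their norms are unrestricted. The hypothesis of part (ii) also allows singular factors, and it is implied by the deleted hypothesis whenever $\limsup k/N<1$.

\subsection{Discussion}

The critical statistics were found for complex Ginibre products by Akemann, Burda and Kieburg \cite{ABK19,ABK20} and by Liu, Wang and Wang \cite{LWW23}. Their universality was conjectured in \cite{ABK20}, with numerical support. Since Theorem \ref{thm:iid} covers Ginibre matrices, for $\beta=2$ the points $\zeta_j(t)$ form the determinantal bulk process of those papers, up to an affine map. Truncated unitary matrices and $\beta$-Jacobi products were treated in \cite{Ahn22}.

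The complex edge process has since been studied in its own right. Assiotis and Mirsajjadi \cite{AM26} obtain it, and its versions with general initial data, as a Feller diffusion. Assiotis and Li \cite{AL26} characterize it by a martingale problem, and Berezin \cite{Ber26} proves its rigidity. For real Gaussian factors see \cite{HH26}, and see \cite{GOE26} for GOE edge statistics. For non-Gaussian i.i.d.\ entries, the closest result we know is that of Hanin and Nica \cite{HN20}, who show that $|Y(M)u|$ is asymptotically log-normal for a single vector $u$. We know of no earlier result on local singular value statistics at $M\asymp N$ for non-Gaussian i.i.d.\ entries, or in the bulk for general invariant factors.

Condition \eqref{eq:tail} plays the role of the Lee--Yin criterion $s^4\,\PP(|x|>s)\to0$ for Wigner matrices \cite{LY14}. It is weaker, and it allows the norms of the factors to diverge. The exponent $3$ arises because the product involves about $N^3$ copies of $x$, and a copy must have size $N$ to change the length of a delocalized vector appreciably. In the bulk, the law of $x$ survives in the limit through the translation by $\kappa\alpha t$.

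\subsection{Further directions}

We do not treat $M\ll N$, $M\gg N$, or indices with $k/N\to1$ for products. As in \cite[Theorem 1.4]{Ahn23}, our convergence is in finite dimensional distributions. The bulk hypotheses are not claimed to be necessary. In particular, bulk universality with a different centering may well persist when $\E|x|^4=\infty$.

\subsection{Method}

Let $U$ be an independent Haar unitary and write $Y(M)U=QT$, with $Q$ unitary and $T$ upper triangular. We show that the singular values of $Y(M)$ with index near $k$ are determined, up to an error that vanishes as $L\to\infty$, by the diagonal block of $T$ with indices in $(k-L,k+L]$. The estimate behind this, Proposition \ref{prop:local}, is uniform in $N$ and in the spectrum. The block is a product of $2L\times2L$ matrices that are close to scalars. Universality thus reduces to a diffusion approximation in fixed dimension, and so to a second order expansion for a single factor.

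Several ingredients have precedents. That corners of an invariant matrix determine its largest eigenvalues goes back to Olshanski and Vershik \cite{OV96} and Borodin and Olshanski \cite{BO01}, and this structure underlies \cite{AM26}. Proposition \ref{prop:local} is a quantitative version that also reaches the bulk. It is stated in terms of the finite $S$-transform of \cite{AFPU24}; for the behavior of characteristic polynomials under taking corners, see \cite{GM20}. The use of QR factorizations for Lyapunov exponents is classical \cite{New86}. For Gaussian factors, the diffusion limit of the top left block is the covariance equation of Li, Nica and Roy \cite{LNR22}; see also \cite{LDNR26}.

\subsection{Organization}

Section \ref{sec:schur} proves the localization estimate. Section \ref{sec:limits} constructs the limits and gives a criterion for convergence to them. We verify the criterion for invariant factors in Section \ref{sec:inv}, and for i.i.d.\ entries in Sections \ref{sec:edge} (edge) and \ref{sec:bulk} (bulk).

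\section{Schur Complements and the Finite $S$-Transform}\label{sec:schur}

This section contains two facts that do not involve products. The first compares a matrix with its Schur complements through the coefficients of the characteristic polynomial. The second recovers eigenvalues from these coefficients.

A random Hermitian matrix is \emph{invariant} if its law is preserved by unitary conjugation. For an $n\times n$ matrix $P\ge0$, let $e_j(P)$ be the $j$th elementary symmetric polynomial of its eigenvalues. For $1\le j\le\operatorname{rank}P$ put
\[ r_j(P)=\frac{j}{n-j+1}\,\frac{e_j(P)}{e_{j-1}(P)}. \]
Up to inversion, these are the values of the finite $S$-transform.

\begin{proposition}\label{prop:local}
There is an absolute constant $C$ with the following property. If $P\ge0$ is an invariant $N\times N$ matrix of rank at least $b$, and $0\le a<j\le b$, then
\[ \big\|\log r_j(P)-\log r_{j-a}(P[a,b])\big\|_{L^2}\le C\big((b-j+1)^{-1/2}+(j-a)^{-1/2}\big). \]
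\end{proposition}

In the next lemma, either $k=0$ and $J=\Z_{>0}$, or $k\to\infty$ and $J=\Z$. In both cases $N-k\to\infty$.

\begin{lemma}\label{lem:roots}
Let $z^N_{1-k}\ge\cdots\ge z^N_{N-k}\ge0$ have elementary symmetric polynomials $e_j^N$. Suppose that
\[ e^N_{k+j}/e^N_{k+j-1}\to\varrho_j\in(0,\infty)\qquad\text{for each }j\in J. \]
Suppose also that $j\varrho_j\to0$ as $j\to+\infty$ and, if $J=\Z$, that $j/\varrho_{-j}\to0$. Then each $z_j^N$ converges to a limit $z_j\in(0,\infty)$, which is a measurable function of the sequence $\varrho$. If $k=0$, then $\sum_jz_j=\varrho_1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We first remove one row and column. Fix $n>b$ and condition on the spectra of $P_N,\ldots,P_n$. Then $P_n$ is still invariant, and almost surely has rank at least $b$. Call its eigenvalues $y=(y_1,\ldots,y_n)$, and let $y^{(i)}$ be this list without $y_i$.

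The matrix $P_{n-1}$ is the compression of $P_n$ to the complement of a unit vector $u$, which is uniformly distributed when written in an eigenbasis. By Cramer's rule,
\[ e_j(P_{n-1})=\sum_i|u_i|^2e_j(y^{(i)}). \]
This also holds over $\HH$, since we may rescale the eigenvectors to make $u$ real. We can write $|u_i|^2=g_i/\sum_lg_l$, where the $g_i$ are i.i.d.\ Gamma variables with mean $1$ and variance $2/\beta$. Put
\[ \ell=n-j,\qquad q_i=\frac{e_j(y^{(i)})}{e_j(y)},\qquad d_i=\frac{e_{j-1}(y^{(i)})}{e_{j-1}(y)}-q_i. \]
Then $0\le q_i\le1$, $\sum q_i=\ell$ and $\sum d_i=1$. Moreover $d_i\ge0$, because $d_i$ has the sign of $y_i(e_{j-1}^2-e_je_{j-2})(y^{(i)})$, which is nonnegative by Newton's inequality. With $G=\sum g_iq_i$ and $D=\sum g_id_i$, we obtain
\[ \theta_n:=\log r_j(P_n)-\log r_j(P_{n-1})=\log(1+D/G)-\log(1+1/\ell). \]

All moments of $D$ are bounded, and $\|G-\ell\|_4\le C\sqrt\ell$. Concavity of the logarithm gives
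\[ \E e^{-sG}=\prod_i(1+2sq_i/\beta)^{-\beta/2}\le(1+2s/\beta)^{-\beta\ell/2}. \]
So the negative moments of $G$ are at most those of a Gamma variable with shape $\beta\ell/2$ and mean $\ell$. It follows that $\E\theta_n^2\le C$ for all $\ell\geq 1$, and that $\|1/G\|_4\le C/\ell$ for $\ell\ge9$. In the latter case $\E(D/G)^2\le C\ell^{-2}$, and
\[ \E\frac DG=\frac1\ell-\frac{2}{\beta\ell^2}\sum_id_iq_i+\E\frac{D(G-\ell)^2}{\ell^2G}=\frac1\ell+O(\ell^{-2}). \]
Thus the conditional mean and the conditional second moment of $\theta_n$ are both $O((n-j)^{-2})$. Summing the martingale parts and the conditional means separately over $b<n\le N$, we get
\begin{equation}\label{eq:corner}
\|\log r_j(P)-\log r_j(P_b)\|_{L^2}\le C(b-j+1)^{-1/2}.
\end{equation}

Now $P_b^{-1}$ is invariant, and its bottom right corner of size $b-a$ is $P[a,b]^{-1}$. For an invertible $n\times n$ matrix we have $r_j(A)=1/r_{n-j+1}(A^{-1})$. Applying \eqref{eq:corner} to $P_b^{-1}$ with index $b-j+1$ therefore gives
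\[ \|\log r_j(P_b)-\log r_{j-a}(P[a,b])\|_{L^2}\le C(j-a)^{-1/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:roots}]
Consider the Laurent polynomial
\[ F_N(w)=\frac{1}{e_k^Nw^k}\prod_i(1+wz_i^N)=\sum_j\frac{e^N_{k+j}}{e_k^N}\,w^j. \]
The ratios $e_j^N/e_{j-1}^N$ decrease in $j$. By dominated convergence, $F_N$ converges locally uniformly on $\C\setminus\{0\}$ to a function $F$ determined by $\varrho$. The Laurent coefficients of $F$ indexed by $J$ are positive. Since $j\varrho_j\to0$, we have $\log F(w)=o(w)$ as $w\to+\infty$.

The winding number of $F_N$ on $|w|=R$ is $\#\{i:z_i^N>1/R\}-k$. It converges to that of $F$ for all but countably many $R$. Hence each $z_j^N$ has a limit $z_j\in[0,\infty]$, which is read off from the winding numbers of $F$.

Suppose that $z_l=0$; we may take $l\ge1$. Put $\sigma_N=\sum_{i\ge l}z_i^N$. For fixed $w>0$,
\[ \frac{wF_N'(w)}{F_N(w)}=\Big(\sum_{i<l}\frac{wz_i^N}{1+wz_i^N}-k\Big)+(1+o(1))\,w\sigma_N. \]
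The bracket is nondecreasing in $w$ and at most $l-1$. Comparing $w=1$ with $w=2$ shows that $\sigma_N$ is bounded. If $\sigma$ is a limit point, then $wF'/F-\sigma w$ is bounded on $[1,\infty)$, so $e^{-\sigma w}F(w)$ lies between two powers of $w$ for large $w$. For $\sigma>0$ this contradicts $\log F(w)=o(w)$. For $\sigma=0$ it contradicts the positivity of the coefficients. So $z_l>0$.

If $J=\Z$, the same argument for $F(1/w)$ shows that $z_l<\infty$. If $k=0$, then $\sum_j z_j\le\varrho_1$, and for $w>0$
\[ \frac{F'(w)}{F(w)}\ge\frac{\varrho_1-\sum_{i\le l}z_i}{1+wz_l}\xrightarrow[l\to\infty]{}\varrho_1-\sum_iz_i. \]
The right side must vanish, since $\log F(w)=o(w)$.
\end{proof}

\section{Limiting Processes}\label{sec:limits}

Here we prove Theorem \ref{thm:limits} and reduce the main theorems to an estimate for one factor.

\begin{proposition}\label{prop:transfer}
Let $P_N(t)\ge0$, $t>0$, be $N\times N$ random matrices whose joint law is invariant under simultaneous unitary conjugation. Let $y_j(t)$ be their eigenvalues in decreasing order, and let $\gamma$ be a positive function.
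\begin{enumerate}[(i)]
\item If $P_N(t)[0,d]\Rightarrow\sP^{(d)}(\gamma(t))$ for every $d$, then
\[ \log y_j(t)-\log N\Rightarrow\xi_j(\gamma(t))\qquad\text{and}\qquad\tr P_N(t)\Rightarrow\sum_je^{\xi_j(\gamma(t))}. \]
\item If $k,N-k\to\infty$ and $P_N(t)[k-L,k+L]\Rightarrow e^{L\gamma(t)}\sP^{(2L)}(\gamma(t))$ for every $L$, then
\[ \log y_{k+j}(t)-\log\frac{N-k}k\Rightarrow\zeta_j(\gamma(t)). \]
\end{enumerate}
\end{proposition}

To apply this to products, let $Q_0$ be a Haar unitary independent of the factors. Choose QR factorizations
\[ X(m)Q_{m-1}=Q_mR_m \]
measurably, with $R_m$ having nonnegative diagonal. The matrices $P(M)=Q_0^*Y(M)^*Y(M)Q_0$ are jointly invariant and have eigenvalues $y_j(M)$. For $a=a(N)$ and $b=a+d$ with $d$ fixed, put
\[ S_m=(Q_{m-1}^*X(m)^*X(m)Q_{m-1})[a,b]. \]
Let $\cF_m$ be a filtration to which $Q_m$ and $R_m$ are adapted.

\begin{proposition}\label{prop:step}
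Let $s_m>0$ and $\delta_m\ge0$ be $\cF_0$-measurable, with $\sum_{m\le tN}\delta_m\to\gamma(t)$ in probability for a function $\gamma$ as in Theorem \ref{thm:inv}. Suppose that for each $t$, with probability tending to one, the first $a$ diagonal entries of all $R_m$, $m\le tN$, are nonzero. Suppose also that for each $t$ and each smooth compactly supported function $\phi$ on $d\times d$ Hermitian matrices,
\begin{equation}\label{eq:step}
\sum_{m\le tN}\Big|\E[\phi(S_m/s_m)\mid\cF_{m-1}]-\phi(1)-\frac{\delta_m}\beta\Delta\phi(1)\Big|\to0\quad\text{in probability}.
\end{equation}
Then $\big(\prod_{m\le tN}s_m\big)^{-1}P(\lfloor tN\rfloor)[a,b]\Rightarrow\sP^{(d)}(\gamma(t))$.
\end{proposition}

Both proofs use the triangular form of $\sP^{(N)}$. Let $\mathsf N$ be the upper triangular process with
\[ \mathsf N_{jl}=\mathsf B_{jl}\quad(j<l),\qquad \mathsf N_{jj}(t)=\tfrac12\mathsf B_{jj}(t)-\tfrac12\big(j-1+\tfrac1{2\beta}\big)t, \]
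and let $\mathsf T$ solve $d\mathsf T=d\mathsf N\,\mathsf T$ with $\mathsf T(0)=1$. It\^o's formula gives $d(\mathsf T^*\mathsf T)=\mathsf T^*d\mathsf B\,\mathsf T$. Since $\mathsf B$ is invariant, $\mathsf T^*\mathsf T$ has the law of $\sP^{(N)}$.

If $T$ is upper triangular with invertible top left $a\times a$ block, then $(T^*T)[a,b]=Z^*Z$, where $Z$ is the diagonal block of $T$ with indices in $(a,b]$. Diagonal blocks of triangular matrices multiply. Hence, as processes,
\begin{equation}\label{eq:block}
\sP^{(N)}(t)[a,b]\overset{d}{=}e^{-at}\,\sP^{(b-a)}(t),\qquad \log\sP^{(1)}(t)=\mathsf B_{11}(t)-t/\beta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limits} and Proposition \ref{prop:transfer}]
Consider case (ii), and fix finitely many indices $j$ and times $t$. An invariant matrix of rank less than $b$ almost surely has a singular $P[a,b]$. So the hypothesis implies that $\operatorname{rank}P_N(t)\ge k+L$ with probability tending to one. On this event, Proposition \ref{prop:local} shows that the vector $(\log r_{k+j}(P_N(t)))_{j,t}$ is within $O(L^{-1/2})$ in $L^2$ of
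\[ \big(\log r_{L+j}(P_N(t)[k-L,k+L])\big)_{j,t}\;\Rightarrow\;\big(\log r_{L+j}(\sP^{(2L)}(\gamma(t)))+L\gamma(t)\big)_{j,t}. \]
Therefore the laws on the right are Cauchy in the Prokhorov metric as $L\to\infty$, and $(\log r_{k+j}(P_N(t)))_{j,t}$ converges to their limit.

By \eqref{eq:block}, the hypothesis holds for $P_N(t)=e^{kt}\sP^{(N)}(t)$ with $\gamma(t)=t$. This example defines a limit process $\mathsf r_j(t)$ that depends only on $\beta$. In general, $r_{k+j}(P_N(t))\Rightarrow\mathsf r_j(\gamma(t))$.

Apply Proposition \ref{prop:local} to the example with $a=k+j-1$ and $b=k+j$. Together with \eqref{eq:block} it gives $\sup_j\|\log\mathsf r_j(t)+jt\|_{L^2}<\infty$. By Chebyshev's inequality and Borel--Cantelli, $j^{-1}\log\mathsf r_j(t)\to-t$ almost surely as $j\to\pm\infty$.

Now use Skorokhod's representation for all $j$ and finitely many times. The numbers $z_j^N=\frac k{N-k}y_{k+j}(t)$ satisfy the hypotheses of Lemma \ref{lem:roots} with $\varrho_j=\mathsf r_j(\gamma(t))$. So they converge to a fixed function of $\mathsf r(\gamma(t))$, which we denote by $e^{\zeta_j(\gamma(t))}$.

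Case (i) is proved in the same way, with the corners $[0,d]$ in place of the windows. There $z_j^N=y_j(t)/N$, and $\varrho_j$ is the limit of $r_j(P_N(t))/j$. The statement about the trace is the last assertion of Lemma \ref{lem:roots}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
After rescaling the factors we may assume $s_m=1$. Pointwise convergence of monotone functions to a continuous limit is locally uniform, so $\max_{m\le tN}\delta_m\to0$ in probability. Taking $\phi=1$ near the identity in \eqref{eq:step} shows that $\max_{m\le tN}\|S_m-1\|\to0$ in probability.

Let $f$ be smooth and compactly supported, and such that $1+f(S)$ is the upper triangular Cholesky factor of $S$ for $S$ near $1$. With probability tending to one, the diagonal block of $R_m$ with indices in $(a,b]$ equals $1+f(S_m)$ for all $m\le tN$. On that event $P(M)[a,b]=Z_M^*Z_M$, where $Z_0=1$ and
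\[ Z_m-Z_{m-1}=f(S_m)Z_{m-1}. \]

Let $\lambda(H)$ be the upper triangular part of $H$ with its diagonal halved. Then
\[ f(1+H)=\lambda(H)-\lambda(\lambda(H)^*\lambda(H))+O(\|H\|^3). \]
Apply \eqref{eq:step} to the real coordinates of $f$ and to their pairwise products. We find that the compensator and the predictable bracket of $\sum_{m\le tN}f(S_m)$ converge to those of $\mathsf N(\gamma(t))$. The total variation of the compensator is tight, and the Lindeberg condition holds. By the martingale central limit theorem, this sum converges in path space to $\mathsf N\circ\gamma$.

Finally we use a theorem of Kurtz and Protter \cite[Theorem 5.4]{KP91}. Suppose that semimartingales with bounded jumps, tight brackets and compensators of tight variation converge in law to a continuous limit. Then the solutions of a linear equation driven by them converge to the solution driven by the limit. Hence $Z_{\lfloor tN\rfloor}\Rightarrow\mathsf T(\gamma(t))$.
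\end{proof}

\section{Proof of Theorem \ref{thm:inv}}\label{sec:inv}

Let $\cF_0$ be generated by $Q_0$ and the singular values of all the factors, and let $\cF_m$ be generated by $\cF_0$ and $X(1),\ldots,X(m)$. Given $\cF_{m-1}$, the matrix $Q_{m-1}^*A(m)Q_{m-1}$ is invariant with a fixed spectrum. We use the following expansion.

\begin{lemma}\label{lem:haar}
Let $A\ge0$ be a deterministic $n\times n$ matrix with $\tr A=1$, let $U$ be a Haar unitary, and let $S=(U^*AU)_d$. Then, with constants depending only on $d$ and $\phi$, we have $\E\|S-1\|^4\le C\sv(A)^2$ and
\[ \E\phi(S)=\phi(1)+\frac{\sv(A)}\beta\Delta\phi(1)+O\big(\sv(A)^{3/2}+\sv(A)/n\big). \]
\end{lemma}

\begin{proof}
Let $A^\circ=A-1$, so that $\Tr(A^\circ)^2=n^2\sv(A)$. Clearly $\E S=1$. Conjugation acts irreducibly on the traceless Hermitian matrices, which form a space of dimension $(n-1)(\beta n/2+1)$. Therefore
\[ \Var\Tr(HS)=\frac{n^2\sv(A)\,\big(\Tr H^2-(\Tr H)^2/n\big)}{(n-1)(\beta n/2+1)}=\frac2\beta\sv(A)\big(1+O(1/n)\big)\Tr H^2. \]
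For a unit vector $w$, the variable $w^*(S-1)w$ has the law of $\sum a_ig_i/\sum g_i$. Here the $a_i$ are the eigenvalues of $A^\circ$ and the $g_i$ are the Gamma variables of Section \ref{sec:schur}. This ratio is independent of its denominator, so its fourth moment is
\[ \frac{\E(\sum a_i(g_i-1))^4}{\E(\sum g_i)^4}\le C\sv(A)^2. \]
Taylor's formula completes the proof.
\end{proof}

\subsection{The edge}
Take $a=0$, $s_m=\tr A(m)$ and $\delta_m=\sv(A(m))$. By \eqref{eq:clock}, $\max_{m\le tN}\delta_m\to0$ in probability, so Lemma \ref{lem:haar} gives \eqref{eq:step}. Part (i) follows from Propositions \ref{prop:step} and \ref{prop:transfer}(i), the latter applied to $P(\lfloor tN\rfloor)/\prod_{m\le tN}s_m$.

\subsection{The bulk}
Let $A$ satisfy the spectral hypothesis of part (ii). By scaling we may assume $\|A\|=1$. Let $v_1,v_2,\ldots$ be independent standard Gaussian vectors in $\F^N$, and let $\Pi_a$ be the projection onto the span of $A^{1/2}v_1,\ldots,A^{1/2}v_a$. Put
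\[ A^{\langle a\rangle}=A^{1/2}(1-\Pi_a)A^{1/2}. \]
If $U$ comes from applying Gram--Schmidt to the $v_i$, then $U^*A^{\langle a\rangle}U=0\oplus(U^*AU)[a,N]$. Moreover, with $v=v_{a+1}$,
\begin{equation}\label{eq:rankone}
A^{\langle a+1\rangle}=A^{\langle a\rangle}-\frac{A^{\langle a\rangle}vv^*A^{\langle a\rangle}}{v^*A^{\langle a\rangle}v}.
\end{equation}

Let $a\le k+L$ and $\tau_a=\Tr A^{\langle a\rangle}$. We have $0\le A^{\langle a\rangle}\le1$, and interlacing gives $\tau_a\ge cN$. By \eqref{eq:rankone} and concentration of Gaussian quadratic forms, given $v_1,\ldots,v_a$,
\begin{equation}\label{eq:tau}
\tau_a-\tau_{a+1}=\frac{v^*(A^{\langle a\rangle})^2v}{v^*A^{\langle a\rangle}v}=\frac{\Tr(A^{\langle a\rangle})^2}{\tau_a}+O_{L^2}(N^{-1/2}),
\end{equation}
and this difference lies in $[0,1]$. Since $\tau_a$ is symmetric in $v_1,\ldots,v_a$, the Efron--Stein inequality gives $\Var\tau_a=O(1)$. Hence $\Var\log\tau_a=O(N^{-2})$.

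Next,
\[ \sv\big((U^*AU)[a,N]\big)=\frac{\Tr(A^{\langle a\rangle})^2}{\tau_a^2}-\frac1{N-a}. \]
This quantity is $O(1/N)$, and by \eqref{eq:rankone} it changes by $O(N^{-2})$ when $a$ increases by one. Also, \eqref{eq:tau} gives $c_{a+1}(A)-c_a(A)=-\delta_a(A)+O(N^{-3/2})$. For $a=k-L$ we conclude that
\begin{equation}\label{eq:center}
\delta_a(A)=\delta_k(A)+O(N^{-2}),\qquad c_a(A)=c_k(A)+L\delta_k(A)+O(N^{-3/2}).
\end{equation}

Let $b=k+L$. Given $v_1,\ldots,v_a$, the matrix $S=(U^*AU)[a,b]$ is a corner of the invariant matrix $(U^*AU)[a,N]$. So $e^{-c_a(A)}S=e^{\omega}\hat S$, where $\omega=\log\tau_a-\E\log\tau_a$ and $\hat S$ is conditionally as in Lemma \ref{lem:haar}. Since $\E\omega=0$, $\|\omega\|_2=O(1/N)$ and $\|\hat S-1\|_2=O(N^{-1/2})$, we get
\[ \E\phi(e^\omega\hat S)=\E\phi(\hat S)+O(N^{-3/2})=\phi(1)+\frac{\delta_k(A)}\beta\Delta\phi(1)+O(N^{-3/2}). \]
Thus \eqref{eq:step} holds with $s_m=e^{c_a(A(m))}$ and $\delta_m=\delta_k(A(m))$. The condition on the diagonal of $R_m$ holds because $\operatorname{rank}A(m)>b$. By \eqref{eq:center} and Proposition \ref{prop:step}, the matrices $\exp(-\sum_{m\le tN}c_k(A(m)))P(\lfloor tN\rfloor)$ satisfy the hypothesis of Proposition \ref{prop:transfer}(ii). This proves part (ii). \qed

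\section{Proof of Theorem \ref{thm:iid}(i)}\label{sec:edge}

From now on $\F=\R$ or $\C$, and $\cF_m$ is generated by $Q_0,X(1),\ldots,X(m)$. We write $\bx$ or $\bx_i$ for a row of $\sqrt NX$. The symbol $o_K(1)$ denotes a quantity that vanishes when first $N\to\infty$ and then $K\to\infty$. Put
\[ x'=x1_{|x|\le K}-\E[x1_{|x|\le K}]. \]
Comparing $x$ with $x'$ shows that the variables $|\bx w|^2$, $|w|\le1$, are uniformly integrable. In particular, there is $c_0>0$ such that
\begin{equation}\label{eq:small}
\PP(|\bx w|\ge|w|/2)\ge c_0\qquad\text{for all $N$ and $w$.}
\end{equation}

\subsection{Sufficiency}
Assume \eqref{eq:tail}. Let $\hat x=x1_{|x|\le N}$, $\tilde x=\hat x-\E\hat x$ and $\nu=1+\E|\hat x|^4$, and define $\hat X$ and $\wt X$ entrywise. Then
\[ \PP(X\ne\hat X)=o(1/N),\qquad\E\hat x=o(N^{-2}),\qquad\E|x|^21_{|x|>N}=o(1/N),\qquad\nu=o(N). \]
Let $W(m)$ consist of the first $d$ columns of $Q_m$. Denote its rows by $W_l(m)$, and put $h_m=\sum_l|W_l(m)|^4\le d^2$.

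\begin{claim}\label{cl:h}
We have $\sup_m\E h_m=O(1/N)$.
\end{claim}

\begin{claim}\label{cl:edge}
For $a=0$ and $h=h_{m-1}$,
\[ \Big|\E[\phi(S_m)\mid\cF_{m-1}]-\phi(1)-\frac{\Delta\phi(1)}{\beta N}\Big|\le\frac CN\big(o(1)+\sqrt{\nu h}+\nu h\big), \]
where the $o(1)$ is deterministic and uniform in $m$.
\end{claim}

Since $\nu=o(N)$, the claims give \eqref{eq:step} with $s_m=1$ and $\delta_m=1/N$. Propositions \ref{prop:step} and \ref{prop:transfer}(i) then give the convergence. In the two proofs we condition on $\cF_{m-1}$ and write $W=W(m-1)$, so that $S_m=\frac1N\sum_i(\bx_iW)^*(\bx_iW)$.

\begin{proof}[Proof of Claim \ref{cl:h}]
By uniform integrability there is a constant $K$ with $\E[(\bx W)^*(\bx W)1_{|\bx W|\le K}]\ge3/4$. By Hoeffding's inequality, $S_m\ge1/2$ with probability $1-O(e^{-cN})$. On this event $W(m)=X(m)WR^{-1}$ with $\|R^{-1}\|^2\le2$, so $h_m\le4N^{-2}\sum_i|\bx_iW|^4$. Rosenthal's inequality gives $\E|\hat\bx W|^4\le C(1+\nu h_{m-1})$. Hence
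\[ \E h_m\le\frac CN+\frac{C\nu}N\,\E h_{m-1}. \]
The claim follows, because $\nu/N\to0$ and $\E h_0=O(1/N)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:edge}]
The map $T\mapsto\phi(T^*T)$ is bounded and Lipschitz, and $\|\hat X-\wt X\|=o(N^{-3/2})$. So at a cost $o(1/N)$ we may replace $S_m$ by $\wt S=\frac1N\sum_i\chi_i^*\chi_i$, where $\chi_i=\tilde\bx_iW$. We have $\E\wt S=1+o(1/N)$ and, for fixed $H$,
\[ N\Var\Tr(H\wt S)=\Var(\tilde\bx WHW^*\tilde\bx^*)=\tfrac2\beta\Tr H^2+o(1)+O(\nu h). \]
It remains to bound the second order Taylor remainder, which is at most $C\min(\|D\|^2,\|D\|^3)$ for $D=\wt S-1$.

Let $\chi_i'=\bx_i'W$, and let $D'$ be the centered version of $\frac1N\sum_i\chi_i'^*\chi_i'$. Then $\E\|D'\|^3\le C_KN^{-3/2}$. Rosenthal's inequality gives
\[ \E|\chi_i'|^4\le C(1+\nu h),\qquad\E|\chi_i-\chi_i'|^4\le o_K(1)+C\nu h. \]
Consequently $N\,\E\|D-D'\|^2\le C(o_K(1)+\sqrt{\nu h}+\nu h)$. To finish, use $\min(\|D\|^2,\|D\|^3)\le C(\|D'\|^3+\|D-D'\|^2)$, and let $K\to\infty$ after $N$.
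\end{proof}

\subsection{Necessity}
Suppose the convergence holds at time $t$, and let $M=\lfloor tN\rfloor$. Let $u$ be an independent uniform unit vector. Then $J_m=|Y(m)u|^2$ is a nonnegative martingale with mean $1$.

We first identify the limit of $J_M$. For Gaussian entries, the direct part of the theorem and its proof show that $J_M$ converges to the log-normal variable $\sP^{(1)}(t)$, and that $\tr P(M)\Rightarrow\sum_je^{\xi_j(t)}$. In that case $\E(\tr P(M))^2\le\E J_M^2=(1+\frac{2}{\beta N})^M$ is bounded. Hence $\E\sum_je^{\xi_j(t)}=1$.

For general $x$ we also have $\E\sum_jy_j(M)/N=1$. By Fatou's lemma,
\[ \lim_{l\to\infty}\limsup_{N\to\infty}\E\sum_{j>l}y_j(M)/N=0. \]
Now $J_M$ has the law of $\sum_jy_j(M)|u_j|^2$. So it converges to $\sum_je^{\xi_j(t)}g_j$, with independent Gamma variables $g_j$ as before. This limit does not depend on the law of $x$, so it has the law of $\sP^{(1)}(t)$. The means converge too, and Doob's inequality gives
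\begin{equation}\label{eq:doob}
\limsup_{N\to\infty}\PP\Big(\max_{m\le M}J_m\ge2K\Big)\le\frac{\E(\sP^{(1)}(t)-K)_+}{K}=O(K^{-2}).
\end{equation}

Optional stopping also gives $\PP(\min_{m\le M}J_m\le\eta)\le\PP(J_M\le\sqrt\eta)+\sqrt\eta$. Fix $\eta>0$ so that this is below $1/4$ for large $N$. Call a vector \emph{spread} if at least $c_0N/2$ of its coordinates have modulus at least $\frac12\sqrt{\eta/N}$. By \eqref{eq:small} and Hoeffding's inequality, with probability at least $2/3$ all the vectors $Y(m)u$, $1\le m\le M$, are spread.

Suppose that \eqref{eq:tail} fails, so that $p:=\PP(|x|>s)\ge c_1s^{-3}$ along a sequence $s\to\infty$. Fix a large $A$, and take $N=\lfloor s/A\rfloor$ and $K=A^2\eta/10$. Let $v$ be spread, with $|v|^2<2K$. For each row $i$ and each of the large coordinates $l$ of $v$, consider the event
\[ |x_{il}|>s,\qquad\Big|\sum_{l'\ne l}x_{il'}v_{l'}\Big|\le2|v|. \]
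It has probability at least $3p/4$. It forces $|(Xv)_i|\ge\frac12A\sqrt\eta-o(1)$, and hence $|Xv|^2\ge2K$. Two such events occur together with probability at most $p^2$, and $N^2p\to0$ because $x$ has finite variance. By Bonferroni's inequality,
\[ \PP(|Xv|^2\ge2K)\ge c\,N^2p\ge c'A^{-3}/N, \]
with $c'$ independent of $A$.

Let $\pi=\PP(\max_{m\le M}J_m\ge2K)$. Summing over the first passage time gives $\pi\ge c'A^{-3}\frac{M-1}{N}(2/3-\pi)$. Thus $\pi\ge c''A^{-3}$. For large $A$ this contradicts the bound $O(A^{-4})$ from \eqref{eq:doob}. \qed

\section{Proof of Theorem \ref{thm:iid}(ii)}\label{sec:bulk}

Fix $L$, and put $a=k-L$, $b=k+L$ and $s=(1-a/N)e^{-\kappa\alpha/N}$. For a unitary $Q$, let $E_n$ be the span of its first $n$ columns, and let $W$ consist of its columns with indices in $(a,b]$. We write $p_E$ for the projection onto a subspace $E$, and $\one=(1,\ldots,1)^*$. Given a sequence $\eta_N\to0$, call $Q$ \emph{flat} if
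\[ \max_l|(p_{E_n})_{ll}-\alpha|\le\eta_N\quad(n=a,b),\qquad|\one^*W|\le\eta_N\sqrt N. \]
The main work is in the following one-step statement.

\begin{theorem}\label{thm:onestep}
Let $X$ be one factor, let $Q$ be a deterministic unitary, and let $S=(Q^*X^*XQ)[a,b]$.
\begin{enumerate}[(i)]
\item For a suitable $\eta_N\to0$, the unitary factor in the QR factorization of $XQ$ is flat with probability $1-o(1)$, uniformly in $Q$.
\item The quantity $\E\phi(S/s)-\phi(1)-\frac{\Delta\phi(1)}{\beta(N-a)}$ is $O(1/N)$ uniformly in $Q$, and $o(1/N)$ uniformly over flat $Q$.
\end{enumerate}
\end{theorem}

This gives \eqref{eq:step} with $s_m=s$, $\delta_m=1/(N-a)$ and $\gamma(t)=t/(1-\alpha)$. The condition on the diagonal of $R_m$ follows from Claim \ref{cl:inv} below. Since
\[ s^{\lfloor tN\rfloor}=(1-k/N)^{\lfloor tN\rfloor}e^{-\kappa\alpha t}e^{L\gamma(t)}(1+o(1)), \]
Theorem \ref{thm:iid}(ii) follows from Propositions \ref{prop:step} and \ref{prop:transfer}(ii).

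\subsection{Proof of Theorem \ref{thm:onestep}}

We use Lindeberg's method, replacing one row at a time. Call $X$ \emph{mixed} if the rows $\bx_i$ of $\sqrt NX$ are independent, and each consists of i.i.d.\ copies of $x$ or of i.i.d.\ standard Gaussians, except that a bounded number of rows may be zero. Let $X^{(i)}$ be $X$ with row $i$ set to zero. A superscript $(i)$ means that a quantity is computed from $X^{(i)}$.

Let $E$ be a deterministic subspace with $a\le\dim E\le b$. Put $H=X^*X+N^{-10}$, and let $B_E$ be the inverse of the compression of $H$ to $E$, extended by zero. All estimates below are uniform in $E$, in the type of each row, and in the deterministic vectors that appear.

For a row $\bx$ and Hermitian $A,A'$, direct expansion gives
\begin{equation}\label{eq:cov}
\Cov(\bx A\bx^*,\bx A'\bx^*)=\frac2\beta\Tr AA'+\kappa\sum_lA_{ll}A'_{ll},
\end{equation}
with $\kappa=0$ for a Gaussian row. Moreover, for bounded $|w|$ and $\|B\|$, the variables
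\begin{equation}\label{eq:UI}
|\bx w|^4\quad\text{and}\quad N^{-1}|\bx B\bx^*-\Tr B|^2\quad\text{are uniformly integrable.}
\end{equation}
Indeed, the corresponding forms in $x'$ have bounded moments of all orders, and they approximate these two forms in $L^4$ and $L^2$ respectively.

The proof rests on three claims.

\begin{claim}\label{cl:inv}
There is $c>0$ such that for mixed $X$, with probability $1-O(e^{-cN^{1/3}})$, we have $|Xv|\ge c|v|$ for all $v\in E$.
\end{claim}

Thus $\|B_E\|\le C$ outside a negligible event, on which we still have $\|B_E\|\le N^{10}$. We omit the contribution of this event from moment estimates.

\begin{claim}\label{cl:laws}
Let $X$ be mixed, let $B=B_E$, and let $u$ be a unit vector.
\begin{enumerate}[(a)]
\item With probability $1-o(1)$, we have $\tr B=\frac\alpha{1-\alpha}+o(1)$, and $(XBX^*)_{ii}=\alpha+o(1)$ simultaneously for all rows $i$ that were not set to zero.
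\item For each $\eta>0$, $\PP\big(\big|u^*Bu-\frac{|p_Eu|^2}{1-\alpha}\big|>\eta\big)=o(1/N)$.
\item If $u\in E$, then $\E\,u^*B^2u=(1-\alpha)^{-3}+o(1)$.
\item If $u\in E$, then $N^{-1/2}\one^*XBu\to0$ in probability.
\end{enumerate}
\end{claim}

\begin{claim}\label{cl:row}
Let $B\ge0$ and $w$ be deterministic, with bounded norms. Put $\chi=\bx w$, $q=\bx B\bx^*/N$, $\bar q=\tr B$ and $\omega=\frac1N|\sum_lw_lB_{ll}|^2$. Let $\E$ and $\E_G$ refer to rows with entries distributed as $x$ and as standard Gaussians. Then
\[ N(\E-\E_G)\frac{|\chi|^2}{1+q}=\kappa\bigg(\frac{|w|^2\frac1N\sum_lB_{ll}^2}{(1+\bar q)^3}-\frac{\sum_l|w_l|^2B_{ll}}{(1+\bar q)^2}\bigg)+O(\omega)+o(1). \]
\end{claim}

We first deduce Theorem \ref{thm:onestep} from the claims. On the event of Claim \ref{cl:inv}, the following statements hold up to errors $O(N^{-9})$. The projection onto $XE_n$ is $XB_{E_n}X^*$. The $n$th column of the unitary factor of $XQ$ is $XB_{E_n}u/(u^*B_{E_n}u)^{1/2}$, where $u$ is the $n$th column of $Q$. So part (i) follows from Claim \ref{cl:laws}(a), (b) and (d).

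For part (ii), put $\psi(S)=\phi(S/s)$. On the event of Claim \ref{cl:inv} we have $S\le(Q^*HQ)[a,b]\le(1+CN^{-10})S$. So we may redefine
\[ S=(Q^*HQ)[a,b]=(W^*B_{E_b}W)^{-1}. \]
Let the rows of $X$ before row $i$ have the law of $x$, and let those after it be Gaussian. Put
\[ B=B_{E_a}^{(i)},\qquad B'=B_{E_b}^{(i)},\qquad\wt W=B'WS^{(i)}. \]
Block inversion and the Sherman--Morrison formula give
\begin{equation}\label{eq:update}
B'-B=\wt W(S^{(i)})^{-1}\wt W^*,\qquad S=S^{(i)}+\Theta,\qquad\Theta=\frac{(\bx_i\wt W)^*(\bx_i\wt W)}{N(1+q)},
\end{equation}
where $q=\bx_iB\bx_i^*/N$.

Condition on $X^{(i)}$, and let $\Lambda_i$ be the change in the conditional expectation of $\psi(S)$ when row $i$ is switched from Gaussian to the law of $x$. By Claim \ref{cl:inv} we may assume $\|B'\|\le C$. We may also assume $\|S^{(i)}\|\le C$, since otherwise $\psi(S)=0$ for both laws. Then $\|\wt W\|\le C$ by \eqref{eq:update}.

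Expand $\psi$ to second order around $S^{(i)}$. By \eqref{eq:UI}, the remainder has expectation $o(N^{-2})$. At the same cost we may replace $q$ by $\tr B$ in the second order term, which we then evaluate by \eqref{eq:cov}. The result is
\begin{equation}\label{eq:Lambda}
\Lambda_i=\psi'(S^{(i)})\big[(\E-\E_G)\Theta\big]+O\Big(N^{-2}\sum_l|\wt W_l|^4\Big)+o(N^{-2}),
\end{equation}
where $\wt W_l$ are the rows of $\wt W$. Claim \ref{cl:row} applies to each quadratic form of $\Theta$. It shows that $\Lambda_i=O(N^{-2})$ for every $Q$.

Now let $Q$ be flat. Apply Claim \ref{cl:laws}(b) to $B$ and $B'$, taking for $u$ the coordinate vectors, the vector $\one/\sqrt N$, and finitely many vectors in the range of $W$. By a union bound and the first identity in \eqref{eq:update}, with probability $1-o(1)$,
\[ S^{(i)}=1-\alpha+o(1),\qquad\max_l\Big|B_{ll}-\frac\alpha{1-\alpha}\Big|=o(1),\qquad\max_l|\wt W_l|=o(1),\qquad|\one^*\wt W|=o(\sqrt N). \]
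On this event the errors in \eqref{eq:Lambda} are $o(N^{-2})$. Also $\omega=o(1)$ in Claim \ref{cl:row} for every $w=\wt Wz$ with $|z|=1$. That claim therefore gives
\[ N^2(\E-\E_G)\Theta=\kappa\big(\alpha^2(1-\alpha)-\alpha(1-\alpha)\big)\wt W^*\wt W+o(1)=-\kappa\alpha(1-\alpha)^2\,\wt W^*\wt W+o(1). \]
On the same event $\wt W^*\wt W=(1-\alpha)^2W^*B'^2W+o(1)$. By Claim \ref{cl:laws}(c), the expectation of the right side tends to $(1-\alpha)^{-1}$. Finally, $\psi'(S^{(i)})=(1-\alpha)^{-1}\phi'(1)+o(1)$. Summing over $i$, we obtain
\[ \E\psi(S)-\E_G\psi(S)=-\frac{\kappa\alpha}N\,\phi'(1)[1]+o(1/N) \]
for flat $Q$, and $O(1/N)$ for all $Q$. Here $\E_G$ refers to a matrix with all rows Gaussian.

For Gaussian $X$, the original matrix $NS$ is Wishart with $N-a$ degrees of freedom. Hence, by the choice of $s$,
\[ \E_G\psi(S)=\phi(1)+\frac{\kappa\alpha}N\,\phi'(1)[1]+\frac{\Delta\phi(1)}{\beta(N-a)}+o(1/N). \]
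Adding the last two displays proves part (ii). \qed

\subsection{Proofs of the claims}

\begin{proof}[Proof of Claim \ref{cl:inv}]
We follow the net argument of \cite{LPRT05,RV08}. Take $c_0$ so that \eqref{eq:small} holds for both types of row, and fix $0<\theta<\min(c_0/4,(1-\alpha)/3)$. Form $\hat X$ by deleting the entries with $|x_{il}|>N^{1/3}$. Form $X^\circ$ by deleting the entire rows that contain such an entry. Each row is affected with probability $O(N^{-1/3})$. So, outside probability $O(e^{-cN})$, at most $\theta N$ rows are deleted or zero.

By Lata{\l}a's theorem \cite{Lat05}, an $N\times N$ matrix with independent centered entries and bounded fourth moments has expected norm $O(\sqrt N)$. Since $\|\E\hat X\|=o(1)$, this gives $\E\|\hat X\|\le C$. By Talagrand's convex concentration inequality, $\|X^\circ\|\le\|\hat X\|\le K_0$ outside probability $O(e^{-cN^{1/3}})$. We work on these two events and bound $|X^\circ v|\le|Xv|$ from below.

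For a fixed unit vector $v$, \eqref{eq:small} gives $|X^\circ v|\ge c_1:=\sqrt{c_0}/4$ outside probability $e^{-cN}$. Put $\rho=c_1/(4K_0)$. For fixed $r$, the unit vectors with at most $r$ nonzero coordinates have a $\rho$-net of polynomial size. Hence, outside probability $O(e^{-cN})$, we have $|X^\circ v|\ge c_1/2$ for all unit $v$ within distance $\rho$ of such a vector.

For any other unit vector $v$, the coordinates of modulus at most $r^{-1/2}$ have norm at least $\rho/2$. The Berry--Esseen theorem in $\R^\beta$, applied to these coordinates, gives
\[ \PP(|\bx v|\le\eta)\le C(\eta^\beta+r^{-1/2})\le2C\eta^\beta\qquad\text{for }r=\lceil\eta^{-2\beta}\rceil, \]
with $C$ independent of $\eta$. If $|X^\circ v|\le\eta\sqrt\theta$, then at least $(1-2\theta)N$ undeleted rows satisfy $|\bx_iv|\le\eta$. This has probability at most $2^N(2C\eta^\beta)^{(1-2\theta)N}$. The vectors of this kind in $E$ have an $\eta\sqrt\theta/(2K_0)$-net of size $(C'/\eta)^{\beta\dim E}$. Since $\dim E\le(1-3\theta)N$, a union bound with $\eta$ small finishes the proof.
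\end{proof}

\begin{proof}[Proof of Claim \ref{cl:laws}]
Put $q_i=\bx_iB^{(i)}\bx_i^*/N$ and $\chi_i=\bx_iB^{(i)}u$. The Sherman--Morrison formula gives
\begin{equation}\label{eq:SM}
B^{(i)}-B=\frac{B^{(i)}\bx_i^*\bx_iB^{(i)}}{N(1+q_i)},\qquad(XBX^*)_{ii}=\frac{q_i}{1+q_i},\qquad\bx_iBu=\frac{\chi_i}{1+q_i}.
\end{equation}
In particular $0\le\Tr(B^{(i)}-B)\le\|B^{(i)}\|$, and $(B^{(i)}-B)u$ is $O(N^{-1/2})$ in $L^2$. The boundedly many zero rows do not affect the averages below.

(a) By \eqref{eq:UI}, $\PP(|q_i-\tr B^{(i)}|>\eta)=o(1/N)$ for each $\eta>0$. So $\max_i|q_i-\tr B|\to0$ in probability. On the other hand, $\sum_iq_i/(1+q_i)=\Tr XBX^*=\alpha N+o(N)$. Together these prove (a).

(b) We may assume $u\in E$. Since $u^*HBu=1$,
\[ 1=\frac1N\sum_i\E\frac{\overline{\bx_iu}\,\chi_i}{1+q_i}+o(1)=\frac{1-\alpha}N\sum_i\E\,u^*B^{(i)}u+o(1)=(1-\alpha)\E\,u^*Bu+o(1). \]
Here we used (a) and the boundedness of $\overline{\bx_iu}\,\chi_i$ in $L^2$.

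For concentration, reveal the rows one at a time. The martingale differences of $u^*Bu$ are $-(\E_i-\E_{i-1})\vartheta_i$, where $\vartheta_i=|\chi_i|^2/(N(1+q_i))$. Split $\vartheta_i$ according to whether $N\vartheta_i\le K$. Apply Azuma's inequality to the bounded parts and Chebyshev's inequality to the rest. This gives
\[ \PP(|u^*Bu-\E u^*Bu|>\eta)\le2e^{-c\eta^2N/K^2}+\frac{C}{\eta^2N}\max_i\E\big[|\chi_i|^41_{|\chi_i|^2>K}\big], \]
and (b) follows from \eqref{eq:UI}.

(c) Since $B=BHB$,
\[ \E\,u^*Bu=\frac1N\sum_i\E\frac{|\chi_i|^2}{(1+q_i)^2}+o(1)=(1-\alpha)^2\,\E\,u^*B^2u+o(1). \]
The left side tends to $(1-\alpha)^{-1}$.

(d) By \eqref{eq:SM} and (a), $N^{-1/2}\one^*XBu=\frac{1-\alpha}N\sum_i\chi_i+o(1)$ in probability. For $i\ne j$, let $B^{(ij)}$ be computed with both rows removed. Then $\chi_i$ and $\chi_j$ are within $O(N^{-1/2})$ in $L^2$ of the uncorrelated centered variables $\bx_iB^{(ij)}u$ and $\bx_jB^{(ij)}u$. Hence $\E|\frac1N\sum_i\chi_i|^2\to0$.
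\end{proof}

\begin{proof}[Proof of Claim \ref{cl:row}]
With $Z=\sqrt N(q-\bar q)$ we have the identity
\[ \frac1{1+q}=\frac1{1+\bar q}-\frac{Z}{\sqrt N(1+\bar q)^2}+\frac{Z^2}{N(1+\bar q)^2(1+q)}. \]
Formula \eqref{eq:cov} evaluates $\E|\chi|^2Z$ and $\E Z^2$. So it suffices to prove, for both laws, that
\begin{equation}\label{eq:third}
\E\frac{|\chi|^2Z^2}{1+q}=\frac{|w|^2\,\E Z^2}{1+\bar q}+O(\omega)+o(1).
\end{equation}

\emph{Step 1: bounded entries.} Let $\chi'$ and $Z'$ be the linear form and the centered quadratic form built from $x'$. Then $\E|\chi'|^2Z'^2-\E|\chi'|^2\,\E Z'^2$ is the joint cumulant of three quadratic forms, with matrices $A_1=ww^*$ and $A_2=A_3=B/\sqrt N$. It is a sum over the partitions of the six index slots that have no singletons and connect the three forms. Up to transposes and cumulants of $x'$, the resulting terms are
\begin{gather*}
\Tr A_1A_2A_3,\qquad\sum_l(A_r)_{ll}(A_sA_t)_{ll},\qquad\sum_l\prod_r(A_r)_{ll},\\
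\sum_{l,l'}\prod_r(A_r)_{ll'},\qquad\sum_{l,l'}(A_r)_{ll}(A_s)_{ll'}(A_t)_{l'l'},
\end{gather*}
where $\{r,s,t\}=\{1,2,3\}$. The first four are $O(1/N)$, because $A_1$ has bounded trace norm and $\|A_2\|=O(N^{-1/2})$. The last is $O(N^{-1/2})$ if $s\ne1$, by Cauchy--Schwarz. If $s=1$ it equals $\omega$, and its coefficient is a product of third cumulants, which is bounded independently of $K$. Hence
\begin{equation}\label{eq:bounded}
\E|\chi'Z'|^2=|w|^2\,\E Z^2+O(\omega)+o_K(1).
\end{equation}

\emph{Step 2: very large entries.} Let $\mathcal E=\{\max_l|x_l|>\sqrt N\}$, so that $\PP(\mathcal E)\to0$. We have $Z^2/(1+q)\le C(N+|\bx|^2)$. Separating $x_l$ from the other entries gives
\[ \E\frac{|\chi|^2Z^2}{1+q}1_{\mathcal E}\le C\sum_l\E\big[(1+|w_l|^2|x|^2)\,|x|^21_{|x|>\sqrt N}\big]\le C\,\E\big[|x|^41_{|x|>\sqrt N}\big]\to0. \]

\emph{Step 3: approximation.} We show that
\begin{equation}\label{eq:approx}
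\|(\chi Z-\chi'Z')1_{\mathcal E^c}\|_2=o_K(1).
\end{equation}
Split $Z=Z_o+Z_d$ into off-diagonal and diagonal parts, and likewise $Z'$. Burkholder's inequality gives $\|\chi-\chi'\|_4+\|Z_o-Z_o'\|_4=o_K(1)$. It also gives $\|\chi\|_4+\|Z'\|_4\le C$ for $N\ge N_0(K)$. So only $\chi(Z_d-Z_d')$ remains.

Off $\mathcal E$ we have $Z_d-Z_d'=N^{-1/2}\sum_lB_{ll}h(x_l)$, where
\[ h(x)=\big(|x|^2-1-|x'|^2+\E|x'|^2\big)1_{|x|\le\sqrt N}. \]
The fourth moment assumption gives $\E h=o(1/N)$, $\E h^2=o_K(1)$ and $\E|x|^2h^2=o(N)$. Expanding the product of the two sums of independent variables, we get
\[ \E\Big|\chi\,N^{-1/2}\sum_lB_{ll}h(x_l)\Big|^2\le C\big(\E h^2+N^{-1}\E|x|^2h^2+N(\E h)^2\big)=o_K(1). \]
This proves \eqref{eq:approx}.

For fixed $K$, the variables $|\chi'Z'|^2$ are uniformly integrable, while $q-\bar q\to0$ in probability. Hence
\[ \E\big[|\chi'Z'|^2(1+q)^{-1}1_{\mathcal E^c}\big]=(1+\bar q)^{-1}\E|\chi'Z'|^2+o(1). \]
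Combining this with \eqref{eq:bounded}, Step 2 and \eqref{eq:approx}, and letting $K\to\infty$ after $N$, gives \eqref{eq:third}.
\end{proof}

\end{document}
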